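# Szemerédi's theorem with $N^{\varepsilon}$ random differences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge3$ and $\varepsilon>0$, and let $S$ be a random subset of $\{1,\dots,N\}$ of expected size $N^\varepsilon$. We prove that, with high probability, every dense subset of $\{1,\dots,N\}$ contains a $k$-term arithmetic progression with common difference in $S$. The threshold is therefore $N^{o(1)}$ for every $k$. The best previous bounds were $N^{1-2/k+o(1)}$ and $N^{1-c/\log\log k}$. We also prove the recurrence and mean convergence conjectures of Frantzikinakis, Lesigne and Wierdl for all selection probabilities $n^{-a}$ with $0<a<1$. These results follow from a deterministic theorem: progressions whose differences are drawn from any measure with power Fourier decay are controlled by Gowers norms.

## 1. Introduction

Call $S\subset[N]=\{1,\dots,N\}$ *$(k,\delta)$-intersective* if every $A\subset[N]$ with $|A|\ge\delta N$ contains a $k$-term progression with common difference in $S$. How large must a random set be to have this property?

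For $k=2$ the answer has order $\log N$ [Bou]. Frantzikinakis, Lesigne and Wierdl [FLW16] conjectured the same for every $k$. Altman [Alt] proved the case $k=3$ assuming that correlation sequences can be approximated uniformly by combinations of nilsequences. Briët and Green [BGr] later found correlation sequences with no such approximation. The unconditional upper bounds are all powers of $N$:

| Sufficient size | Source |
|---|---|
| $N^{1-2^{2-k}+o(1)}$ | Christ [Chr]; Frantzikinakis–Lesigne–Wierdl [FLW12] |
| $N^{1-1/k+o(1)}$ | Frantzikinakis–Lesigne–Wierdl [FLW16] |
| $N^{1-1/\lceil k/2\rceil+o(1)}$ | Briët–Dvir–Gopi [BDG]; Briët–Gopi [BGo] |
| $N^{1-2/k+o(1)}$ | Briët–Castro-Silva [BC]; for $k=3$ this follows from [AGKM] |
| $O(N^{1-c/\log\log k})$ | Dahia [Dah] |

Thus the best exponent was $1/3$ for $k=3$, and it tended to $1$ as $k\to\infty$. We show that the true exponent is $0$ for every $k$.

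**Theorem 1.** *Fix $k\ge3$ and $\varepsilon,\delta\in(0,1)$. Let $S\subset[N]$ contain each element independently with probability $\sigma\ge N^{-1+\varepsilon}$. With probability $1-o(1)$, the set $S$ is $(k,\delta)$-intersective. Moreover, with probability $1-o(1)$ and simultaneously for all $A\subset[N]$, the number of $k$-term progressions in $A$ with difference in $S$ is $\sigma$ times the number with difference in $[N]$, up to an error $o(\sigma N^2)$.*

**Theorem 2.** *Let $0<a<1$, and let $S\subset\mathbb N$ contain each $n$ independently with probability $n^{-a}$. Almost surely the following hold for every $k$.*

1. *Every set of positive upper density contains a $k$-term progression with difference in $S$.*
2. *For every probability-preserving transformation $T$ and all bounded $F_1,\dots,F_{k-1}$, the averages*
$$\frac1{|S\cap[N]|}\sum_{n\in S\cap[N]}T^nF_1\,T^{2n}F_2\cdots T^{(k-1)n}F_{k-1}$$
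*converge in $L^2$ to the same limit as the averages over $[N]$.*

Both statements were conjectured in [FLW16] for decreasing probabilities $\omega(1/n)$, and proved there for $a<1/k$.

**Theorem 3.** *Fix $k\ge3$ and $\varepsilon,\delta\in(0,1)$, and fix a prime $p\ge p_0(k,\varepsilon)$. Let $S\subset\mathbb F_p^n$ contain each element independently with probability $p^{-(1-\varepsilon)n}$. With probability $1-o(1)$ as $n\to\infty$, every subset of $\mathbb F_p^n$ of density at least $\delta$ contains a $k$-term progression with nonzero difference in $S$.*

Here the previous upper bound was $p^{(1-2/k+o(1))n}$ [BC]. The known lower bounds have order $n^{k-1}$ [Alt, Bri, AT].

All three results come from one deterministic theorem. For a finite abelian group $G$ and $f=(f_0,\dots,f_{k-1})$ with $f_j:G\to[-1,1]$, put
$$\Lambda_d(f)=\mathbb E_{x\in G}\prod_{j=0}^{k-1}f_j(x+jd).$$
For real $g$, the Gowers norms are given by $\|g\|_{U^s}^{2^s}=\mathbb E_{x\in G,h\in G^s}\Delta_hg(x)$, where $\Delta_hg(x)=\prod_{\omega\in\{0,1\}^s}g(x+\omega\cdot h)$.

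**Theorem 4.** *Let $k\ge3$ and $\varepsilon>0$, and put $L=L(k,\varepsilon)=(3k^3)^{\lceil1/\varepsilon\rceil}$. For every $\theta>0$ there are $s\ge2$, $\tau>0$ and $N_0$ with the following property. Let $G$ be a finite abelian group whose order is at least $N_0$ and has no prime factor $\le L$. Let $\mu$ be a probability measure on $G$ with*
$$\Big|\sum_d\mu(d)\chi(d)\Big|\le|G|^{-\varepsilon}\quad\text{for every nontrivial character }\chi.$$
*If $\min_j\|f_j\|_{U^s}\le\tau$, then $\sum_d\mu(d)|\Lambda_d(f)|\le\theta$.*

The proof uses compactness and gives no explicit rate in the bound $N^{o(1)}$. The conjectured threshold $\log N$ remains open.

**Outline.** If Theorem 4 fails, a variational argument produces functions that reproduce themselves. Up to noise and a structured factor, $f_j(x)$ is the product of the other functions along a progression through $x$. Because $\mu$ has small Fourier coefficients, averaging over a fixed list of auxiliary differences removes the noise.

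Take random differences $d_1,\dots,d_t$. For $v\in\mathbb Z^t$, let $Y_v$ record the functions on a large window of auxiliary translates of $x+v\cdot d$. Each $Y_v$ is then close to a polynomial in a few others. Let $H(\eta)$ be the information needed to describe one window to precision $\eta$, given its structured part. We prove two incompatible estimates.

- A few of the $Y_v$ determine all those in a large ball. Many of those are independent, because a sum of $\lceil1/\varepsilon\rceil$ differences is nearly uniform. This forces $H(\eta)$ to grow like a power of $1/\eta$.
- Linearizing the polynomial and applying the entropy power inequality gives $H(\eta^{3/2})\ll\log(1/\eta)H(\eta)$.

Section 2 deduces Theorems 1–3. Sections 3 and 4 show that no such array $(Y_v)$ exists. Section 5 builds one from a counterexample to Theorem 4. Self-correction along small-bias directions was used in [BSVW] for low-degree tests that pass with probability near $1$. Here the correlation may be arbitrarily small.

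## 2. Deduction of Theorems 1–3

We use a union bound over nilsequences, as in [Alt]. Theorem 4 replaces the approximation hypothesis made there.

**Lemma 5.** *Fix $s\ge2$ and $\tau>0$. Let $G=\mathbb Z/P\mathbb Z$ with $P$ a large prime, or $G=\mathbb F_p^n$ with $p$ fixed. The set of functions $G\to[-1,1]$ contains a $\tau$-net for the $U^s$ norm of size $\exp((\log|G|)^{O(1)})$.*

*Proof.* We first find $c>0$ and a family $\mathcal F$ of $\exp((\log|G|)^{O(1)})$ functions $G\to[-1,1]$ with the following property: if $|g|\le2$ and $\|g\|_{U^s}>\tau$, then $|\mathbb E\,g\phi|\ge c$ for some $\phi\in\mathcal F$.

In $\mathbb F_p^n$, the inverse theorem [TZ] says that $g$ correlates with the phase of a possibly nonclassical polynomial of degree less than $s$. Up to constants there are $p^{O(n^{s-1})}$ such polynomials.

For $\mathbb Z/P\mathbb Z$, identify the group with $[P]$ and split it into three intervals of length less than $P/2$. For one of them, say $I$, we have $\|g1_I\|_{U^s[P]}\gg_s\tau$, since a cube modulo $P$ inside $I$ is an integer cube. By the inverse theorem [GTZ], $g1_I$ correlates with an $(s-1)$-step nilsequence of bounded complexity. To any fixed accuracy, these nilsequences have an $\ell^\infty[P]$-net of size $P^{O(1)}$ ([Alt, Proposition 2.2], based on [BGSZ]). In both settings, taking real and imaginary parts and rescaling gives $\mathcal F$.

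Given $f:G\to[-1,1]$, start with $f^*=0$. While $|\mathbb E(f-f^*)\phi|>c/3$ for some $\phi\in\mathcal F$, add $\pm c\phi/3$ to $f^*$ so that $\|f-f^*\|_2^2$ decreases by at least $c^2/9$. This stops within $9/c^2$ steps, so there are $|\mathcal F|^{O(1)}$ possible outcomes. Two functions with the same outcome are within $\tau$ in $U^s$. Choose one function for each outcome. ∎

**Proposition 6.** *Fix $k\ge 3$ and $\varepsilon,\theta\in(0,1)$. Let $G$ be cyclic of prime order, or $\mathbb F_p^n$ with $p>L(k,\varepsilon/4)$ fixed. Let $|G|^{-1+\varepsilon}\le\sigma\le1$, and let $(X_d)_{d\in G}$ be independent Bernoulli variables with means $\sigma_d\le\sigma$. If $|G|$ is large, then with probability at least $1-|G|^{-10}$,*
$$\sup_f\Big|\sum_d(X_d-\sigma_d)\Lambda_d(f)\Big|\le\theta\sigma|G|.$$

*Proof.* Put $m=\sigma|G|$. Choose independent Bernoulli variables $X'_d\ge X_d$ of mean $\sigma$. By Bernstein's inequality, outside an event of probability $O(|G|e^{-cm^{1/3}})$, we have $|\sum_d(X'_d-\sigma)\chi(d)|\le m^{2/3}$ for every character $\chi$. Then $S'=\{d:X'_d=1\}$ has at most $2m$ elements, and its uniform measure satisfies the hypothesis of Theorem 4 with $\varepsilon/4$.

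Apply Theorem 4, with $\theta/(12k)$ in place of $\theta$, to this measure and to the uniform measure on $G$. If $\|f_j-f'_j\|_{U^s}\le\tau$ for all $j$, changing one function at a time gives
$$\sum_d(X'_d+\sigma)|\Lambda_d(f)-\Lambda_d(f')|\le\theta m/2.$$
It therefore suffices to prove the bound $\theta m/2$ for tuples from the net in Lemma 5. For each tuple this fails with probability at most $2e^{-c\theta^2m}$, again by Bernstein's inequality. Since $m\ge|G|^\varepsilon$, a union bound finishes the proof. ∎

*Proof of Theorems 1 and 3.* For Theorem 1, take a prime $P\in[kN,2kN]$ and $\sigma_d=\sigma1_{[N]}(d)$. Progressions with first term and difference in $[N]$ do not wrap around. Proposition 6, with $\theta\to0$ slowly, gives the counting statement. By Szemerédi's theorem in Varnavides's form [Var], a set of density $\delta$ contains $\gg_{k,\delta}N^2$ progressions, so $S$ is intersective.

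Theorem 3 follows in the same way from the corresponding lower bound in $\mathbb F_p^n$ (see [BC, §3.1]). The term $d=0$ is negligible. ∎

*Proof of Theorem 2.* Fix $k$ and put $w_d=1_S(d)-d^{-a}$. For each initial segment $I$ of $[2^r,2^{r+1})$, apply Proposition 6 with a prime $P\in[k2^{r+1},k2^{r+2}]$, with $\sigma=2^{-ar}$, and with $\sigma_d=d^{-a}1_I(d)$. By Borel–Cantelli, almost surely
$$\max_I\sup_f\Big|\sum_{d\in I}w_d\Lambda_d(f)\Big|=o(2^{(1-a)r}).$$

We may assume that the $F_j$ take values in $[-1,1]$. Let $F_0$ be the sign of $\sum_{d\in I}w_d\prod_{j\ge1}T^{jd}F_j$. For a point $y$ of the system, set $f_0(x)=F_0(T^xy)1_{[2^r]}(x)$ and $f_j(x)=F_j(T^xy)$ for $j\ge1$, where $x\in[P]$. Integrating the last estimate over $y$ gives
$$\Big\|\sum_{d\in I}w_d\prod_{j\ge1}T^{jd}F_j\Big\|_1=o(2^{(1-a)r}).$$
Summing over dyadic blocks bounds the same expression over $[N]$ by $o(N^{1-a})$.

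Almost surely $|S\cap[N]|\sim\sum_{d\le N}d^{-a}$. The unweighted averages converge [HK], and by partial summation the averages with weights $d^{-a}$ have the same limit. This proves convergence in $L^1$, and hence in $L^2$ by boundedness. Statement 1 follows from Furstenberg's multiple recurrence theorem and correspondence principle [Fur]. ∎

## 3. An information inequality

We write $I(\cdot\,;\cdot)$ for mutual information and use its standard properties [CT]. For a finitely valued random vector $V\in\mathbb R^n$, put
$$\mathcal I(V)=I(V;V+Z)=h(V+Z)-h(Z),$$
where $Z$ is an independent standard Gaussian vector and $h$ is differential entropy. Write $\mathcal I(V\mid A)=I(V;V+Z\mid A)$. This quantity is unchanged if we negate $V$ or add a function of $A$ to it. In this section $C$ denotes absolute constants, independent of $n$. We need four facts.

**(G1)** The function $\lambda\mapsto\mathcal I(\lambda V)$ is nondecreasing for $\lambda\ge0$, and
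$$\tfrac12\mathbb E\big|V-\mathbb E[V\mid V+Z]\big|^2\le\mathcal I(V)\le\tfrac12\mathbb E|V|^2.$$
Indeed, by [GSV] the derivative of $\mathcal I(\sqrt\gamma\,V)$ in $\gamma$ is half the least mean square error in estimating $V$ from $\sqrt\gamma\,V+Z$. That error is nonincreasing in $\gamma$.

**(G2)** If $V$ is a function of $A$, then $0\le\mathcal I(V)-\mathcal I(V\mid A')\le I(A;A')$. The difference equals $I(A';V+Z)$, so this is data processing.

**(G3)** With $\alpha=2^{1/8}$, we have $\mathcal I(V+E)\le\mathcal I(\alpha V)+C\,\mathbb E|E|^2$, however $V$ and $E$ are coupled. To see this, write $Z=Z_1/\alpha+Z_2/\beta$ with independent standard Gaussians and $\alpha^{-2}+\beta^{-2}=1$. Then $V+E+Z$ is a function of $(\alpha V+Z_1,\beta E+Z_2)$. Hence $\mathcal I(V+E)\le\mathcal I(\alpha V)+\mathcal I(\beta E)$, and (G1) applies.

**(G4)** If $V'$ is an independent copy of $V$, then $\mathcal I(V-V')\ge\mathcal I(\sqrt2\,V)$. This is the entropy power inequality [CT], namely $e^{2h(X+X')/n}\ge e^{2h(X)/n}+e^{2h(X')/n}$, for the independent vectors $X=V+Z_1/\sqrt2$ and $X'=-V'+Z_2/\sqrt2$.

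The next lemma concerns three vectors that nearly sum to zero and are nearly pairwise independent. It says that each further digit of precision costs little information. Its use of conditionally independent copies comes from the entropic Balog–Szemerédi–Gowers lemma [Tao].

**Lemma 7.** *Let $A_1,A_2,A_3$ be finitely valued, and put $I_0=\sum_{i<j}I(A_i;A_j)$. Let $V_i\in\mathbb R^n$ be a function of $A_i$, and put $\delta^2=\mathbb E|V_1+V_2+V_3|^2$. For every $\lambda\ge2$,*
$$\mathcal I(\lambda V_1)\le C\big(\mathbb E|V_1|^2+I_0\log\lambda+\lambda^2\delta^2\big).$$

*Proof.* Let $(A'_1,A'_2)$ be a conditionally independent copy of $(A_1,A_2)$ given $A_3$. Put $E=V_1+V_2+V_3$, $E'=V'_1+V'_2+V_3$, and
$$W=V_1-V'_1=V'_2-V_2+E-E'.$$
The chain rule gives
$$I(A_1;W+Z)+I(A_2;W+Z)\le I(A_1,A_2,A_3;W+Z)+I_0.$$
Equivalently,
$$\mathcal I(W)\le\mathcal I(W\mid A_1)+\mathcal I(W\mid A_2)-\mathcal I(W\mid A_1,A_2,A_3)+I_0.\tag{1}$$

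By (G2) and (G4),
$$\begin{aligned}
\mathcal I(W)&\ge\mathcal I(W\mid A_3)\ge\mathcal I(\sqrt2\,V_1\mid A_3)\ge\mathcal I(\sqrt2\,V_1)-I_0,\\
\mathcal I(W\mid A_1)&=\mathcal I(V'_1\mid A_1)\le\mathcal I(V_1),\\
\mathcal I(W\mid A_1,A_2,A_3)&=\mathcal I(V_1\mid A_3)\ge\mathcal I(V_1)-I_0.
\end{aligned}$$
For the remaining term, use (G2), (G3) and $V_2=E-V_1-V_3$:
$$\begin{aligned}
\mathcal I(W\mid A_2)&\le\mathcal I(V'_2+E-E')\le\mathcal I(\alpha V_2)+C\delta^2\\
&\le\mathcal I(\alpha V_2\mid A_3)+I_0+C\delta^2\le\mathcal I(\alpha^2V_1)+I_0+C\delta^2.
\end{aligned}$$

Substituting in (1) gives
$$\mathcal I(2^{1/2}V_1)\le\mathcal I(2^{1/4}V_1)+4I_0+C\delta^2.$$
Apply this to the vectors $2^{(m-1)/4}V_i$ and sum over $0\le m<\lceil4\log_2\lambda\rceil$. The result follows from (G1). ∎

## 4. An array that cannot exist

Fix $k\ge3$ and $\ell\ge1$, and put $L=(3k^3)^\ell$. Fix $J\subset\{0,\dots,k-1\}$ with $q=|J|\ge3$.

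### 4.1. Schemes

Let $t$ be a multiple of $\ell$, and let $e_1,\dots,e_t$ be the standard basis of $\mathbb Z^t$. Consider formal products of symbols $\mathsf y(l,w)$ and $\mathsf b(l,w)$, with $l\in J$ and $w\in\mathbb Z^t$. To *expand* a factor $\mathsf y(l,w)$ *in direction* $i$ is to replace it by
$$\mathsf b(l,w)\prod_{m\in J\setminus\{l\}}\mathsf y\big(m,w+(m-l)e_i\big).$$

A *scheme* is a tuple $E=(E_l)_{l\in J}$ obtained from $(\mathsf y(l,0))_{l\in J}$ by a sequence of expansions in which no direction is used twice, even in different $E_l$. Its *support* is the set of $w$ for which some $\mathsf y(m,w)$ occurs in $E$. For each $t$ there are finitely many schemes.

Split the $t$ coordinates into blocks of length $\ell$, and define
$$\Omega=\{v\in\mathbb Z^t:|v|^2\le tL^2\},\qquad D=\{v\in\{0,\dots,L-1\}^t:v\text{ is constant on each block}\}.$$
Here $|\cdot|$ is the Euclidean norm. Then $D\subset\Omega$ and $|D|=(3k^3)^t$.

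**Lemma 8.** *For some $t\ge k$ there is a set $\Sigma\subset\Omega$ with $|\Sigma|\le|D|/2$ and the following property. For each $v\in\Omega\setminus\Sigma$, some scheme satisfies $|v+w|<|v|$ for all $w$ in its support.*

*Proof.* Choose an integer $A$ with $\sum_{|a|>A}e^{-a^2/L^2}\le1$, and put $n=2kA+1$. Call an integer $a\in[-A,A]$ *popular* for $v$ if at least $k^{n+1}$ coordinates of $v$ equal $a$. Let $\Sigma$ consist of the $v\in\Omega$ with fewer than $k^3$ popular values.

To count $\Sigma$, choose the set $P$ of popular values. Then choose the positions and values of the boundedly many coordinates in $[-A,A]\setminus P$. There are $t^{O_{k,\ell}(1)}$ choices in all. Since $1\le e^{t-|v|^2/L^2}$ on $\Omega$, the other coordinates can be filled in at most $e^t(|P|+1)^t$ ways. Hence $|\Sigma|\le t^{O_{k,\ell}(1)}(ek^3)^t\le|D|/2$ for large $t$.

If $v\in\Omega\setminus\Sigma$, choose popular values $a_0<\dots<a_{k-1}$ with gaps at least $k^2$. For $n$ rounds, expand every factor $\mathsf y(l,w)$ in an unused direction $i$ with $v_i=a_l$. This is possible because at most $k^{n+1}$ expansions are made. Each point of the resulting support has the form
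$$w=\sum_{r=1}^n(l_r-l_{r-1})e_{i_r},\qquad l_r\ne l_{r-1},\quad v_{i_r}=a_{l_{r-1}},$$
with distinct $i_r$.

Define $c(0)=0$ and $c(l+1)=c(l)+(a_l+a_{l+1})/2$. For $m\ne l$ we have $(m-l)a_l\le c(m)-c(l)-k^2/2$. Telescoping gives $2\,v\cdot w\le2kA-nk^2$. Since $|w|^2\le n(k-1)^2$, we obtain $|v+w|^2-|v|^2\le2kA-n<0$. ∎

Fix these $t$ and $\Sigma$ from now on.

### 4.2. Arrays

Let $M$ be a positive integer, and let $e'_1,\dots,e'_M$ be the standard basis of $\mathbb Z^M$. The *window* of radius $R$ is $\Pi_R=J\times\{-R,\dots,R\}^M$. Its elements are called *sites*.

Suppose we are given $Y_w,B_w\in\mathbb R^{\Pi_{R_0}}$ for $w\in\mathbb Z^t$. Let $E_l[v,a]$ be the value of $E_l$ under the substitution
$$\mathsf y(m,w)=Y_{v+w}(m,a),\qquad\mathsf b(m,w)=B_{v+w}(m,a).$$
For $(j,a)\in\Pi_{R_0-k}$, define
$$\Phi^E_v(j,a)=\frac1M\sum_{r=1}^MB_v(j,a)\prod_{l\in J\setminus\{j\}}E_l\big[v,a+(l-j)e'_r\big].\tag{2}$$

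An *array with parameters* $(C_0,M,R_0)$ is a family of random variables $\xi_w=(Y_w,B_w,\nu_w)$, $w\in\mathbb Z^t$, satisfying (A1)–(A5) below. The vectors $Y_w$ and $B_w$ lie in $[-C_0,C_0]^{\Pi_{R_0}}$. The $Y_w$ take values in a fixed finite set, and $\nu_w$ is a probability vector on that set.

Let $\mathcal B$ be the $\sigma$-algebra generated by all the $B_w$ and $\nu_w$. Say that $w$ is *free over* a finite set $W\subset\mathbb Z^t$ if the conditional law of $Y_w$, given $\mathcal B$ and $(Y_{w'})_{w'\in W}$, is $\nu_w$.

- **(A1)** The $\xi_w$ are identically distributed. If $0<\|w-w'\|_\infty<k$, then $\xi_w$ and $\xi_{w'}$ are independent.
- **(A2)** Suppose that, for some $i$, the set $P=\{w'_i:w'\in W\}$ has at most $q-2$ elements, $w_i\notin P$, and $P\cup\{w_i\}$ has diameter less than $k$. Then $w$ is free over $W$. This includes $W=\emptyset$.
- **(A3)** Each $v\in D$ is free over $D\setminus\{v\}$.
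- **(A4)** For every scheme $E$, every $v$ and every $\pi\in\Pi_{R_0-k}$, we have $\mathbb E|Y_v(\pi)-\Phi_v^E(\pi)|^2\le C_0/M$.
- **(A5)** For some $\pi\in\Pi_0$, we have $\mathbb E\operatorname{Var}(Y_0(\pi)\mid\mathcal B)\ge1/C_0$.

**Proposition 9.** *For every $C_0\ge1$ there are $M$ and $R_0$ such that no array with parameters $(C_0,M,R_0)$ exists.*

For the rest of this section, suppose an array is given. Constants may depend on $C_0,k,\ell,t$, but never on $M$, $R_0$ or the array.

Write $(Y,\nu)=(Y_0,\nu_0)$. For $R\le R_0$, an *$(R,\eta)$-estimate* is a random vector $\hat Y\in[-C_0,C_0]^{\Pi_R}$, coupled with $(Y,\nu)$, such that $\|Y(\pi)-\hat Y(\pi)\|_2\le\eta$ at every site of $\Pi_R$. Its *cost* is $I(Y;\hat Y\mid\nu)$. Let $H(R,\eta)$ be the infimum of these costs. Rounding the coordinates gives
$$H(R,\eta)\le k(2R+1)^M\log(2+2C_0/\eta).\tag{3}$$

There is also a constant $c_0>0$ such that
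$$H(0,\eta)\ge c_0\qquad\text{whenever }\eta^2\le1/(2C_0).\tag{4}$$
Indeed, if $Y$ and $\hat Y$ were independent given $\nu$, the mean square error at the site in (A5) would be at least $1/C_0$. Pinsker's inequality therefore gives $1/C_0-\eta^2\le4C_0^2\sqrt{I(Y;\hat Y\mid\nu)/2}$.

We use two operations on estimates.

*Copying.* Take an estimate of cost at most $r$ and a finite set $W\subset\mathbb Z^t$. For each $w\in W$, draw $\hat Y_w$ from $(Y_w,\nu_w)$ according to the conditional law of $\hat Y$ given $(Y,\nu)$, using fresh randomness. Write $Q=(\hat Y_w)_{w\in W}$ and $\mathbf Y=(Y_w)_{w\in\mathbb Z^t}$. The draws are conditionally independent, and $Y_w$ has law $\nu_w$ given $\mathcal B$. Hence
$$I(\mathbf Y;Q\mid\mathcal B)\le\sum_{w\in W}I(Y_w;\hat Y_w\mid\mathcal B)\le|W|r.\tag{5}$$

*Decoding.* Suppose an approximation $\tilde Y$ to $Y_v$ is a function of $\mathcal B$ and some random variable $Q'$. Since $I(Y_v;\mathcal B\mid\nu_v)=0$, its cost satisfies
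$$I(Y_v;\tilde Y\mid\nu_v)\le I(Y_v;Q'\mid\mathcal B).\tag{6}$$
Truncating $\tilde Y$ to $[-C_0,C_0]$ increases neither its cost nor its error.

### 4.3. The cost grows quickly with the precision

**Lemma 10.** *There are constants $K\ge2$ and $c\in\mathbb N$ such that*
$$2H(R,K\eta)\le H(R+c,\eta)$$
*whenever $\eta\ge M^{-1/2}$ and $R+c\le R_0$.*

*Proof.* Put $c=k|\Omega|$. Copy an $(R+c,\eta)$-estimate of cost $r$ to every point of $\Sigma$, obtaining $Q$.

Process the points $v\in\Omega\setminus\Sigma$ in order of increasing length. Take the scheme from Lemma 8, evaluate (2) with $\hat Y_{v+w}$ in place of $Y_{v+w}$, and truncate to obtain $\hat Y_v$. Each step reduces the available window radius by at most $k$. Expression (2) is an average of products of boundedly many bounded factors. So by (A4), input errors at most $\eta'\ge\eta$ give output errors $O(\eta')$.

We obtain $(R,K\eta)$-estimates of all the $Y_v$ with $v\in D$, each a function of $Q$ and $\mathcal B$. By (A3), these $Y_v$ are independent given $\mathcal B$. Hence (5) and (6) give
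$$|D|\,H(R,K\eta)\le\sum_{v\in D}I(Y_v;Q\mid\mathcal B)\le I(\mathbf Y;Q\mid\mathcal B)\le|\Sigma|r.$$
Since $|\Sigma|\le|D|/2$, the lemma follows. ∎

### 4.4. The cost grows slowly with the precision

**Lemma 11.** *There is a constant $C$ such that*
$$H(R,\eta^{3/2})\le C\log(1/\eta)\,H(R+k,\eta)$$
*whenever $M^{-1/4}\le\eta\le1/C$ and $R+k\le R_0$.*

*Proof.* Use the scheme that expands each $\mathsf y(l,0)$ once, in direction $l+1$. Its support is
$$W=\{(m-l)e_{l+1}:l,m\in J,\ l\ne m\},$$
and each $w\in W$ occurs in exactly one factor. Take any $r>H(R+k,\eta)$. Copy an $(R+k,\eta)$-estimate of cost at most $r$ to $W$, obtaining $Q$. Let $\mathcal C$ be generated by $\mathcal B$ and $Q$.

*Step 1: linearization.* In $\Phi_0^E$, substitute $Y_w=\hat Y_w+(Y_w-\hat Y_w)$ and multiply out. By (A1), the errors $Y_w-\hat Y_w$ are pairwise independent. So a product containing at least two errors has $L^2$ norm $O(\eta^2)$. Together with (A4), this gives, on $\Pi_R$,
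$$Y_0=V_*+\sum_{w\in W}V_w+\mathrm{Err}.\tag{7}$$
Here $V_*$ is $\mathcal C$-measurable, and $V_w$ is a function of $Y_w$ and $\mathcal C$. The coordinates of $V_w$ are $O(1)$, and each coordinate of $\mathrm{Err}$ has $L^2$ norm $O(\eta^2)$.

*Step 2: three groups.* Fix $w\in W$, and suppose it lies on the $i$th axis. Let $A_1=Y_w$. Let $A_2$ consist of the $Y_{w'}$ at the other $q-2$ points of $W$ on that axis. Let $A_3$ consist of $Y_0$ and the $Y_{w'}$ at the remaining points of $W$. All indices in $A_3$ have $i$th coordinate $0$.

By (A2), $w$ is free over the indices of $A_2$, and also over those of $A_3$. Each index of $A_2$ is free over all the other indices of $A_2$ and $A_3$ together. So $A_1,A_2,A_3$ are pairwise independent given $\mathcal B$. For $a\ne b$, (5) now gives
$$I(A_a;A_b\mid\mathcal C)\le I(A_a;A_b,Q\mid\mathcal B)=I(A_a;Q\mid A_b,\mathcal B)\le k^2r.$$
Given $\mathcal C$, equation (7) says that $V_w$, a function of $A_2$ and a function of $A_3$ sum to $-\mathrm{Err}$.

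*Step 3: a better estimate on average.* Let $(p_\pi)$ be any probability vector on $\Pi_R$. Multiply coordinate $\pi$ of these three vectors by $\sqrt{rp_\pi}$. Apply Lemma 7 conditionally on $\mathcal C$ with $\lambda=\eta^{-2}$, and take expectations. With independent standard Gaussian vectors $Z_w$, the observations
$$O_w=\big(\eta^{-2}\sqrt{rp_\pi}\,V_w(\pi)\big)_\pi+Z_w$$
satisfy $I(\mathbf Y;O_w\mid\mathcal C)=O(r\log(1/\eta))$. By (G1), the vector $\tilde V_w=\mathbb E[V_w\mid\mathcal C,O_w]$ satisfies
$$\sum_\pi p_\pi\|V_w(\pi)-\tilde V_w(\pi)\|_2^2=O(\eta^4\log(1/\eta)).$$

Let $\tilde Y$ be the truncation of $V_*+\sum_w\tilde V_w$. By (5), (6) and the independence of the $Z_w$, its cost is at most
$$I(\mathbf Y;Q\mid\mathcal B)+\sum_wI(\mathbf Y;O_w\mid\mathcal C)\le Cr\log(1/\eta).$$
By (7), for small $\eta$ we have $\sum_\pi p_\pi\|Y_0(\pi)-\tilde Y(\pi)\|_2^2<\eta^3$.

*Step 4: all sites at once.* Consider the vectors of mean square errors attained by estimates of cost at most $Cr\log(1/\eta)$. They form a convex subset of $\mathbb R^{\Pi_R}$, because we may choose between two estimates with an independent coin. For every $p$, this set contains a point whose $p$-average is less than $\eta^3$. By the separating hyperplane theorem, it contains a point with every coordinate less than $\eta^3$. Letting $r$ decrease to $H(R+k,\eta)$ finishes the proof. ∎

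*Proof of Proposition 9.* Put $n=\lfloor\log(1/\eta)/(2\log K)\rfloor$. Fix $\eta\le1/C$ so small that (4) applies and $2^n\ge2C\log(1/\eta)$. Put $M=\lceil\eta^{-4}\rceil$ and $c'=nc+k$.

Since $\eta K^{-n}\ge\eta^{3/2}\ge M^{-1/2}$, we may apply Lemma 10 $n$ times and then Lemma 11. For $R+c'\le R_0$, this gives
$$2^nH(R,\eta)\le H(R+nc,\eta^{3/2})\le C\log(1/\eta)\,H(R+c',\eta).$$
Thus $H(R+c',\eta)\ge2H(R,\eta)$. If $R_0=mc'$, then (4) gives $H(R_0,\eta)\ge2^mc_0$. For large $m$, this contradicts the polynomial bound (3). ∎

## 5. Proof of Theorem 4

### 5.1. Passing to a limit

Put $\ell=\lceil1/\varepsilon\rceil$. If the theorem fails for some $\theta$, take a counterexample $(G_n,\mu_n,f^{(n)})$ with $s=N_0=n$ and $\tau=1/n$, for each $n\ge2$. Let $X$ be the ultraproduct of the $G_n$ along a nonprincipal ultrafilter. It carries two Loeb probability measures: $dx$, from the uniform measures, and $\mu$, from the $\mu_n$. Norms, inner products and unlabelled integrals refer to $dx$. Put $T^dg(x)=g(x+d)$.

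On powers of $X$ we always use the Loeb measures arising from the finite product measures. We use the following standard facts (see [ES]).

- Fubini's theorem holds for these measures.
- Every bounded measurable function is almost everywhere an ultralimit of uniformly bounded functions.
- Every measurable set differs by a null set from an internal set, meaning an ultraproduct of sets. If it has positive measure, it contains an internal set of positive measure.
- A decreasing sequence of nonempty internal sets has nonempty intersection.

Apart from characters, all functions below are bounded and real.

**Fourier analysis.** A *character* of $X$ is an ultralimit of characters. For $0<|c|\le L$, the map $\chi\mapsto\chi^c$ is a bijection on characters. Distinct characters are orthogonal in $L^2(dx)$ and, by hypothesis, in $L^2(\mu)$.

If $\mu(S)>0$, let $\mu_S$ be the normalized restriction of $\mu$ to $S$, and put $\hat\mu_S(\chi)=\int\chi\,d\mu_S$. By Bessel's inequality, only finitely many $|\hat\mu_S(\chi)|$ exceed any given $\beta>0$. For $w\in\mathbb Z^t$ with $0<\|w\|_\infty<k$,
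$$\int\langle\phi,T^{w\cdot d}\psi\rangle\,d\mu_S^t(d)=\sum_\chi\Big(\int\phi\chi\Big)\Big(\int\psi\bar\chi\Big)\prod_i\hat\mu_S(\chi^{w_i}).\tag{8}$$
This follows from the same identity in $G_n$: all but boundedly many terms have multiplier at most $\beta$, and by Parseval their total is at most $\beta\|\phi\|_2\|\psi\|_2$. In particular,
$$\int\langle\phi,T^{cd}\psi\rangle\,d\mu(d)=\int\phi\int\psi\qquad(0<|c|<k).\tag{9}$$

**The structured factor.** Following [HK, Sze], let $\mathcal Z$ be the $\sigma$-algebra generated by all functions
$$x\mapsto\int_{X^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}g_\omega(x+\omega\cdot h)\,dh\qquad(s\ge1).$$
It is translation invariant. Characters are $\mathcal Z$-measurable, as the case $s=2$ shows. A product of two such functions is again of this form: concatenate the variables and set the unused $g_\omega$ equal to $1$. Their span is therefore dense in $L^2(\mathcal Z)$.

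Call $g$ *uniform* if $\mathbb E[g\mid\mathcal Z]=0$. By the Gowers–Cauchy–Schwarz inequality, this holds exactly when $\|g\|_{U^s}=0$ for every $s$. If $g$ is uniform, then so is $\Delta_hg$ for almost every $h\in X^s$, because
$$\int\|\Delta_hg\|_{U^r}^{2^r}\,dh=\|g\|_{U^{r+s}}^{2^{r+s}}.$$

One of the limit functions $f_j$ is uniform, by monotonicity of the Gowers norms. It therefore suffices to prove the following statement for every nonempty $J\subset\{0,\dots,k-1\}$.

> **P($J$).** If one of the functions $(g_j)_{j\in J}$ is uniform, then $\int\prod_{j\in J}T^{jd}g_j=0$ for $\mu$-almost every $d$.

We induct on $q=|J|$, treating all translates of $\mu$ at once. The case $q=1$ is trivial. For $q=2$, equation (8) shows that the correlation integrates to zero over every set of positive $\mu$-measure. So suppose that $q\ge3$, that the statement holds for smaller sets, and that P($J$) fails. Take $t$ and $D$ from Section 4.

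**Lemma 12.**

1. *Let $J'$ be a set of fewer than $q$ integers, of diameter less than $k$. If one of $(g_j)_{j\in J'}$ is uniform, then $\prod_{j\in J'}T^{jd}g_j$ is uniform for $\mu$-almost every $d$.*
2. *If one of $(g_v)_{v\in D}$ is uniform, then $\prod_{v\in D}T^{v\cdot d}g_v$ is uniform for $\mu^t$-almost every $d$.*

*Proof.* For part 1, translate $J'$ into $\{0,\dots,k-1\}$. We have
$$\Big\|\prod_jT^{jd}g_j\Big\|_{U^s}^{2^s}=\iint\prod_jT^{jd}\Delta_hg_j\,dx\,dh.$$
By P($J'$) and Fubini, this vanishes for almost every $d$.

For part 2, Parseval bounds the $\ell^1$ distance between $\mu_n^{*\ell}$ and the uniform measure by $|G_n|^{1/2-\varepsilon\ell}\to0$. So the vector $y\in X^{t/\ell}$ of block sums of $d$ is uniformly distributed. The points $v\cdot d$, for $v\in D$, are the points $w\cdot y$ with $w\in\{0,\dots,L-1\}^{t/\ell}$.

For functions bounded by $1$, the generalized von Neumann inequality gives, for any $w^0$,
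$$\Big|\iint\prod_w\phi_w(x+w\cdot y)\,dx\,dy\Big|\le\|\phi_{w^0}\|_{U^{|D|-1}}.$$
To recall its proof, choose for each $w\ne w^0$ an index $i$ with $w_i\ne w_i^0$, and substitute $(x,y)\mapsto(x-w_ih_w,\,y+h_we_i)$. The factor $\phi_w$ does not involve $h_w$. In $\phi_{w^0}$, the variable $h_w$ has the invertible coefficient $w_i^0-w_i$. Now apply Cauchy–Schwarz in each $h_w$.

Applying this inequality to the functions $\Delta_hg_v$ shows that $\|\prod_vT^{v\cdot d}g_v\|_{U^s}^{2^s}$ has mean zero over $d$. ∎

Part 1 has a useful consequence. In an integral $\int\prod_{j\in J'}T^{jd}g_j$ with fewer than $q$ factors, we may replace each $g_j$ by $\mathbb E[g_j\mid\mathcal Z]$, for almost every $d$.

**Fixed parts.** Let $F^d(x)$ be a measurable function of $(x,d)$, where $x$ has law $dx$ and $d$ has law $\mu$. Its *fixed part* $\bar F$ is its conditional expectation on the product of the two Loeb $\sigma$-algebras. This product is in general smaller than the Loeb $\sigma$-algebra of $X^2$.

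The map $d\mapsto\bar F^d\in L^2(dx)$ is measurable and essentially separably valued. Testing against products $\phi(x)\psi(d)$ shows that, for each fixed $\phi$,
$$\langle\phi,F^d-\bar F^d\rangle=0\qquad\text{for almost every }d.\tag{10}$$
By Fubini, (10) also holds when $\phi$ depends measurably on other, independent variables.

### 5.2. Functions that reproduce themselves

**Lemma 13.** *There is a constant $C_1$ with the following property. For every $\rho>0$ there are finitely valued functions $f_j$ and $\mathcal Z$-measurable functions $b_j$ $(j\in J)$, all bounded by $C_1$, and a set $S$ with $\mu(S)>0$, such that*
$$\|f_j-\mathbb E[f_j\mid\mathcal Z]\|_2\ge1/C_1$$
*and the functions*
$$F_j^d=b_j\prod_{l\in J\setminus\{j\}}T^{(l-j)d}f_l$$
*satisfy $\|\bar F_j^d-f_j\|_2\le\rho$ for all $d\in S$ and $j\in J$.*

*Proof.* Write $\Lambda_d(f)=\int\prod_{j\in J}T^{jd}f_j$. Split each function in a counterexample to P($J$) into its $\mathcal Z$-measurable and uniform parts. By Lemma 12(1), every term with a $\mathcal Z$-measurable factor vanishes for almost every $d$. After rescaling and choosing a sign, we obtain uniform functions bounded by $1$ with $\operatorname{ess\,sup}_d\Lambda_d(f)=\kappa>0$.

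Put $\gamma=\kappa/k$. Let $\mathcal K$ be the convex set of uniform functions $\phi$ with $|\phi|\le1/\gamma$ and $\mathbb E[\phi^2\mid\mathcal Z]\le1$. Define
$$\lambda=\sup_{f\in\mathcal K^J}\Big(\operatorname*{ess\,sup}_d\Lambda_d(f)-\frac\gamma2\sum_l\|f_l\|_2^2\Big)\ge\frac\kappa2.$$
Given $0<\zeta<\kappa/4$, choose $f\in\mathcal K^J$ and a set $S_0$ of positive measure on which
$$\Lambda_d(f)-\frac\gamma2\sum_l\|f_l\|_2^2>\lambda-\zeta.$$

Let $P_j^d$ be the fixed part of $\prod_{l\ne j}T^{(l-j)d}f_l$. By (10), replacing $f_j$ with $\phi$ turns $\Lambda_d(f)$ into $\langle\phi,P_j^d\rangle$ for almost every $d$. Choose $(g_j)_{j\in J}$ in the essential range of $d\mapsto(P_j^d)_{j\in J}$ on $S_0$. This range is nonempty by essential separability.

We claim that $g_j$ is uniform and $|g_j|\le1$. If $\phi$ is $\mathcal Z$-measurable, Lemma 12(1) gives $\langle\phi,P_j^d\rangle=0$ almost everywhere, so $\langle\phi,g_j\rangle=0$. For general $\phi$, pick $m\in J\setminus\{j\}$. By Cauchy–Schwarz, for almost every $d$,
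$$|\langle\phi,P_j^d\rangle|^2\le\Big(\int T^{jd}|\phi|\;T^{md}f_m^2\Big)\Big(\int T^{jd}|\phi|\prod_{l\ne j,m}T^{ld}f_l^2\Big)\le\|\phi\|_1^2.$$
The last step holds because each integral has fewer than $q$ factors, which we may condition on $\mathcal Z$. Thus $|\langle\phi,g_j\rangle|\le\|\phi\|_1$ for all $\phi$, proving the claim.

By the choice of $S_0$,
$$\langle f_j,g_j\rangle-\frac\gamma2\sum_l\|f_l\|_2^2\ge\lambda-\zeta.$$
In particular $\|f_j\|_2\ge\kappa/4$. For $\phi\in\mathcal K$ we also have $\operatorname{ess\,sup}_d\langle\phi,P_j^d\rangle\ge\langle\phi,g_j\rangle$. The definition of $\lambda$ therefore gives
$$\langle\phi,g_j\rangle-\frac\gamma2\|\phi\|_2^2\le\langle f_j,g_j\rangle-\frac\gamma2\|f_j\|_2^2+\zeta.$$
Equivalently,
$$\|f_j-g_j/\gamma\|_2^2\le\|\phi-g_j/\gamma\|_2^2+2\zeta/\gamma.\tag{11}$$

Put $b_j=1/\max\big(\gamma,\mathbb E[g_j^2\mid\mathcal Z]^{1/2}\big)$. Then $b_jg_j$ is the nearest point to $g_j/\gamma$ in the convex set $\{\phi:\mathbb E[\phi^2\mid\mathcal Z]\le1\}$, and by the claim it lies in $\mathcal K$. Taking $\phi=b_jg_j$ in (11) and using the nearest point inequality gives $\|f_j-b_jg_j\|_2^2\le2\zeta/\gamma$.

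Let $S=\{d:\|P_j^d-g_j\|_2\le\zeta\text{ for all }j\}$, which has positive measure. Since $\bar F_j^d=b_jP_j^d$, the required approximation holds for small $\zeta$. Finally, round the $f_j$ to a sufficiently fine grid and discard a null subset of $S$. The constant $C_1$ depends only on $\kappa$ and $k$. ∎

### 5.3. Constructing the array

Let $C_0$ be large in terms of $C_1,k,t$. Take $M$ and $R_0$ from Proposition 9. Then take $\rho$ sufficiently small and apply Lemma 13. We construct an array with parameters $(C_0,M,R_0)$, which is a contradiction. Implied constants depend only on $C_1,k,t$ unless indicated.

**Step 1: localizing the differences.** There are internal sets $S\supset S_1\supset S_2\supset\cdots$ of positive $\mu$-measure, and a countable group $\Gamma$ of characters, such that:

- if $\chi\notin\Gamma$ and $0<|c|<k$, then $\hat\mu_{S_n}(\chi^c)=0$ for all $n$;
- if $\chi\in\Gamma$, the oscillation of $\chi$ on $S_n$ tends to zero.

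To construct them, suppose $S_1,\dots,S_n$ have been chosen. Let $\Gamma_n$ be generated by the countably many $\chi$ with $\hat\mu_{S_i}(\chi^c)\ne0$ for some $i\le n$ and $0<|c|<k$. Enumerate $\Gamma_n$. By pigeonholing, choose $S_{n+1}\subset S_n$ on which the first $n$ elements of each of $\Gamma_1,\dots,\Gamma_n$ oscillate by at most $1/n$. Put $\Gamma=\bigcup_n\Gamma_n$.

Pick $d_0\in\bigcap_nS_n$. Translate $\mu$, $S$ and the $S_n$ by $-d_0$, and replace $f_j,b_j$ by $T^{jd_0}f_j,T^{jd_0}b_j$. This turns $F_j^d$ into $T^{jd_0}F_j^{d+d_0}$ and preserves everything proved so far. We may thus assume that each $\chi\in\Gamma$ tends to $1$ uniformly on $S_n$.

Put $z(x)=(\chi(x))_{\chi\in\Gamma}$. This is a $\mathcal Z$-measurable map to a compact metrizable group. The operator $\mathbb E[\,\cdot\mid z]$ is the projection onto the closed span of $\Gamma$, so it commutes with translations. For $0<\|w\|_\infty<k$, equation (8) gives
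$$\lim_{n\to\infty}\int\langle\phi,T^{w\cdot d}\psi\rangle\,d\mu_{S_n}^t(d)=\int\mathbb E[\phi\mid z]\,\mathbb E[\psi\mid z].\tag{12}$$

**Step 2: auxiliary differences.** By the definition of the fixed part,
$$\Big\|\int F_j^d\,d\mu_{S_n}(d)-f_j\Big\|_1\le\rho.\tag{13}$$
We claim that almost every $u=(u_1,\dots,u_M)\in S^M$ has the following properties. For all $j$ and $n$, all $r\ne r'$, and all $h=c(u_r-u_{r'})$ with $0<|c|<k$,
$$\Big\|\int F_j^d\,T^hF_j^d\,d\mu_{S_n}(d)-f_j\,T^hf_j\Big\|_1=O(\rho),\tag{14}$$
$$\Big\|\mathbb E\big[(F_j^{u_r}-f_j)(F_j^{u_{r'}}-f_j)\,\big|\,z\big]\Big\|_1\le\rho^2.\tag{15}$$

Put $N^d=F_j^d-\bar F_j^d$, and let $K^d$ be any bounded measurable family. Expanding the square and using (9) gives
$$\iint\Big\|\int N^d\,T^hK^d\,d\mu_{S_n}(d)\Big\|_2^2\,d\mu(u_r)\,d\mu(u_{r'})=\iint\langle N^d,N^{d'}\rangle\langle K^d,K^{d'}\rangle\,d\mu_{S_n}(d)\,d\mu_{S_n}(d').$$
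The right side is zero by (10). The same holds with $N$ and $K$ interchanged. So for almost every $u$ we may replace both copies of $F_j$ in (14) by $\bar F_j$, and (14) follows from Lemma 13.

Similarly, apply (10) twice and test against the countably many characters in $\Gamma$. This allows us to replace both copies of $F_j$ in (15) by $\bar F_j$. Cauchy–Schwarz then gives (15). Fix one such $u$.

**Step 3: the limiting law.** For $(j,a)\in\Pi_{R_0}$, define
$$Y(x)(j,a)=f_j(x+a\cdot u),\qquad B(x)(j,a)=b_j(x+a\cdot u).$$
For each of the finitely many values $y$ of $Y$, put $\nu(x)(y)=\mathbb E[1_{Y=y}\mid\mathcal Z](x)$. Write $\xi=(Y,B,\nu)$.

Choose $x$ uniformly and $d$ according to $\mu_{S_n}^t$. Let $\mathbb P_n$ be the joint law of
$$z=z(x),\qquad\xi_w=\xi(x+w\cdot d)\quad(w\in\mathbb Z^t).$$
These are probability measures on a compact metrizable space. Let $\mathbb P$ be a weak subsequential limit, and let $\mathbb P^z$ be its conditional law given $z$.

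The distance between $z(x+w\cdot d)$ and $z(x)$ tends to zero uniformly for $d\in S_n^t$. Hence $\mathbb P$ is invariant under shifting the index $w$ while keeping $z$ fixed. So almost every $\mathbb P^z$ is stationary. We check (A1)–(A5) for $\mathbb P^z$. Countably many continuous test functions suffice in each case.

*Property (A1).* For continuous $\psi,\phi,\phi'$ and $0<\|w\|_\infty<k$, equation (12) gives
$$\mathbb E_{\mathbb P}\big[\psi(z)\phi(\xi_0)\phi'(\xi_w)\big]=\int\psi(z)\,\mathbb E[\phi(\xi)\mid z]\,\mathbb E[\phi'(\xi)\mid z].$$
Together with stationarity, this proves (A1) for almost every $z$.

*Properties (A2) and (A3).* To show that $w$ is free over $W$ for almost every $z$, it suffices to prove
$$\mathbb E_{\mathbb P}\Big[\psi\cdot\big(1_{Y_w=y}-\nu_w(y)\big)\prod_{w'\in W}1_{Y_{w'}=y_{w'}}\Big]=0\tag{16}$$
for every continuous function $\psi$ of $z$ and finitely many $(B_v,\nu_v)$.

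Under $\mathbb P_n$, for each fixed $d$, the function $\psi$ is $\mathcal Z$-measurable in $x$. The function $1_{Y=y}-\nu(y)$ is uniform. So the product of all factors other than $\psi$ is uniform for almost every $d$. For (A3) this is Lemma 12(2). For (A2), fix all differences except $d_i$, group the factors by their $i$th coordinate, and use Lemma 12(1). Thus (16) holds under every $\mathbb P_n$, and hence under $\mathbb P$.

*Property (A4).* By stationarity we may take $v=0$. Fix a scheme $E$ and a site $(j,a)$. Let $E_l^d$ be the function obtained from $E_l$ by substituting $T^{w\cdot d}f_m$ for $\mathsf y(m,w)$ and $T^{w\cdot d}b_m$ for $\mathsf b(m,w)$. Under $\mathbb P_n$,
$$\Phi_0^E(j,a)-Y_0(j,a)=\frac1M\sum_{r=1}^M(\Psi_r-f_j)(x+a\cdot u),\qquad\Psi_r=b_j\prod_{l\ne j}T^{(l-j)u_r}E_l^d.\tag{17}$$
For the scheme with no expansions, $\Psi_r=F_j^{u_r}$. An expansion in direction $i$ replaces one factor $T^{w\cdot d}f_m$ by $T^{w\cdot d}F_m^{d_i}$.

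Let $r\ne r'$. Consider the last expansion made in any $E_l$ with $l\ne j$, and let $i$ be its direction. No direction is used twice, so $d_i$ enters $\Psi_r$ only through one translate of $F_m^{d_i}$. It enters $\Psi_r\Psi_{r'}$ only through one translate of $F_m^{d_i}\,T^hF_m^{d_i}$, where $h=(l-j)(u_{r'}-u_r)$. By (13) and (14), integrating over $d_i$ undoes this expansion, up to an $L^1$ error $O(\rho)$.

Undoing all the expansions in reverse order gives
$$\Big\|\int(\Psi_r-f_j)(\Psi_{r'}-f_j)\,d\mu_{S_n}^t-(F_j^{u_r}-f_j)(F_j^{u_{r'}}-f_j)\Big\|_1=O(\rho).$$

Now square (17). The diagonal terms contribute $O(1/M)$ pointwise. Let $\Theta$ be the contribution of the other terms; it is a continuous function of the $\xi_w$. By the last estimate and (15), we have $|\mathbb E_{\mathbb P_n}[\psi(z)\Theta]|=O(\rho)$ for every continuous $\psi$ with $|\psi|\le1$. The same holds under $\mathbb P$, so $|\mathbb E_{\mathbb P^z}\Theta|$ has mean $O(\rho)$ over $z$.

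By Markov's inequality and a union bound over schemes and sites, (A4) holds outside a set of $z$ of probability $O_{M,R_0}(\rho)$.

*Property (A5).* Fix $j\in J$. The variance of coordinate $(j,0)$ under $\nu_0$ is at most $C_1^2$. Its $\mathbb P$-mean is $\|f_j-\mathbb E[f_j\mid\mathcal Z]\|_2^2\ge C_1^{-2}$. So its $\mathbb P^z$-mean is at least $C_1^{-2}/2$ on a set of $z$ of probability at least $C_1^{-4}/2$.

This last probability does not depend on $\rho$. For small $\rho$, some $z$ therefore satisfies all five properties, contradicting Proposition 9. This proves P($J$), completes the induction, and proves Theorem 4. ∎
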